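\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\usepackage[margin=30truemm]{geometry}

\title[Toric degenerations and klt singularities]{Toric degenerations of polarized surfaces and deformations of klt singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{stepA}{Step}
\newtheorem{stepB}{Step}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
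\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\begin{abstract}
Let $S$ be a smooth projective surface and let $L$ be an ample line bundle on $S$. We prove that the deformation class of $(S,L)$ degenerates to a normal toric surface if and only if $S$ is rational and $K_S\cdot L<0$. The same condition decides whether it degenerates to a polarized surface whose affine cone is of klt type. We also show that a three-dimensional cyclic quotient singularity can deform to a singularity that is not log canonical for any choice of boundary.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
All varieties in this paper are defined over $\bC$.

\subsection{Deformations and degenerations}
Several classes of singularities in the minimal model theory are stable under small flat deformations. This holds for rational singularities (\cite{elkik}), canonical singularities (\cite{kawamata}), and Kawamata log terminal (klt, for short) singularities of dimension two (\cite{ev}). In higher dimensions, a deformation of a klt singularity need not be $\bQ$-Gorenstein. Sato and Takagi \cite{st} proved that the klt property is preserved if the generic fiber is assumed to be $\bQ$-Gorenstein.

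The usual substitute for the $\bQ$-Gorenstein property is a boundary. A normal variety $X$ is of \emph{klt type} (resp.~\emph{lc type}) if $(X,\Delta)$ is klt (resp.~log canonical) for some effective $\bQ$-divisor $\Delta$; see \cite{dfh}. The theorem of Sato and Takagi leaves the following question.

\begin{ques}\label{ques-klt}
Is every small flat deformation of a klt singularity of klt type, or at least of lc type?
\end{ques}

Two nearby statements are known to fail. The total space of the deformation need not be of klt type (cf.~\cite{singh}), and being of klt type does not pass from a special fiber to nearby fibers (cf.~\cite{st}, \cite{st2}). In the examples of the second kind that we know, the special fiber is not $\bQ$-Gorenstein, so they do not answer Question \ref{ques-klt}.

More generally, one would like to know which singularities degenerate to singularities of klt type. For affine cones and graded deformations this is a problem on polarized varieties. Since normal toric singularities are of klt type, it is closely related to the existence problem for toric degenerations.

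\begin{ques}\label{ques-toric}
Which deformation classes of polarized manifolds degenerate to a normal toric variety? Which degenerate to a polarized variety whose affine cone is of klt type?
\end{ques}

Anderson \cite{anderson} constructs toric degenerations from Newton--Okounkov bodies, but he needs a finitely generated value semigroup and the limit may be non-normal. Normal toric limits are known for $\bP^2$ and for anticanonically polarized del Pezzo surfaces (\cite{manetti}, \cite{hp}, \cite{knp}), and for compactifications of cluster varieties under positivity assumptions (\cite{ghkk}). Arbitrary polarized log Calabi--Yau surfaces with maximal boundary degenerate to \emph{unions} of toric surfaces (see \cite{aab}). In symplectic geometry, Li, Min, and Ning \cite{lmn} construct almost toric fibrations on rational four-manifolds with $c_1\cdot[\omega]>0$. To our knowledge, Question \ref{ques-toric} has not been answered even for blow-ups of $\bP^2$ at general points.

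\subsection{Results}
Our main theorem answers Question \ref{ques-toric} in dimension two. A family of polarized surfaces is a flat projective family of normal surfaces with a relatively ample $\bQ$-line bundle (Definition \ref{defn-family}). We write $C(X,A)$ for the affine cone over $X$ with respect to an ample line bundle $A$.

\begin{thm}[= Theorem \ref{thm-main}]\label{thm-main-intro}
Let $S$ be a smooth projective surface and let $L$ be an ample line bundle on $S$. Then the following conditions are equivalent.
\begin{enumerate}
\item $S$ is rational and $K_S\cdot L<0$.
\item There is a family of polarized surfaces over a smooth connected curve such that one fiber is $(S,L)$ and some fiber is a normal toric surface.
\item There is a family of polarized surfaces over a smooth connected curve such that one fiber is $(S,L)$ and some fiber $(X,A)$ has a cone $C(X,kA)$ of klt type.
\end{enumerate}
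\end{thm}

We do not assume that $-K_S$ is pseudo-effective, and $S$ may contain infinitely many negative curves. The smooth fibers in (2) vary in moduli in general; we do not assert the existence of an isotrivial degeneration.

\begin{cor}[= Corollary \ref{cor-plane}]
Let $S$ be a blow-up of $\bP^2$ at distinct points and let $L=dH-\sum_i m_iE_i$ be an ample divisor on $S$. Then $(S,L)$ satisfies Theorem \ref{thm-main-intro} {\rm (2)} if and only if $\sum_i m_i<3d$.
\end{cor}

\begin{cor}[= Corollary \ref{cor-cone}]
Let $S$ be a smooth projective rational surface and let $L$ be an ample line bundle with $K_S\cdot L<0$. Then, for every sufficiently divisible $k>0$, the cone $C(S,kL)$ and a normal affine toric threefold are fibers of a flat family of cones over a smooth connected curve.
\end{cor}

The toric threefold in this corollary is not necessarily $\bQ$-Gorenstein. For one particular polarization we can arrange it to be a quotient singularity. This gives a negative answer to Question \ref{ques-klt} in the smallest possible dimension.

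\begin{thm}[cf.~Theorem \ref{thm-quotient} and Example \ref{exam-nonlc}]\label{thm-quotient-intro}
Let $S$ be the blow-up of $\bP^2$ at any $n\geq 3$ distinct points that are not collinear, and put $L=nH-\sum_iE_i$. Then $L$ is ample, and there is a flat family of cones over $\bA^1$ whose fiber over any $t\neq0$ is $C(S,L)$ and whose fiber over $0$ is the cyclic quotient singularity
$$\frac{1}{n(n-1)}(1,\,n-1,\,n).$$
If $n\geq10$ and the points are very general, then no neighborhood of the vertex of $C(S,L)$ is of lc type.
\end{thm}

\subsection{Structure of this paper and idea of proofs}
Section \ref{sec-prelim} contains the facts we need on cones, limits of polarized surfaces, and Looijenga pairs.

Section \ref{sec-mmp} is the core of the proof. We blow up a point on an anticanonical cycle of a rational surface, and we let the point run into a node of the cycle. The polarization is in general not nef on the special fiber, so we run a minimal model program (MMP, for short) for it. We do not write the polarization as a klt log canonical divisor. As in \cite{hashizume}, where an MMP is run outside the category of lc pairs, we construct the steps one at a time by controlling the locus of negative curves. Here the negative curves always lie in the cycle, and each step is a klt flip for a boundary that depends on the step. This keeps the special fiber normal. The flipping curve travels around the cycle, possibly many times. We prove termination by finding a positive quantity that drops by at least $-K_S\cdot L$ in each full turn. This MMP may be viewed as an algebraic counterpart of the nodal slides of Symington \cite{symington}. When the surface being blown up is toric, it is closely related to the mutations in \cite{ilten}. Flips and antiflips in families of surfaces are studied in detail in \cite{htu}.

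In Section \ref{sec-toric}, we prove Theorem \ref{thm-main-intro} and the corollaries. We deform $S$ to a surface with an anticanonical cycle, and we apply Section \ref{sec-mmp} repeatedly. Each application lowers the Euler number of the complement of the cycle by one, and the surface is toric when this number is zero.

In Section \ref{sec-examples}, we prove Theorem \ref{thm-quotient-intro} by a direct computation, and we give examples.

\section{Preliminaries}\label{sec-prelim}

We follow \cite{km} for singularities of pairs and the MMP. A $\bQ$-line bundle on $X$ is an element of $\Pic(X)_{\bQ}=\Pic(X)\otimes_{\bZ}\bQ$, written additively. The Picard group of a normal projective rational surface embeds into that of a resolution. Hence it is torsion free, and linear and numerical equivalence agree on such a surface.

\subsection{Cones}
For a normal projective surface $X$ and an ample line bundle $A$, we put
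$$C(X,A):=\Spec\bigoplus_{j\geq0}H^0(X,jA).$$
The next lemma is standard.

\begin{lem}\label{lem-cone}
Suppose that a neighborhood of the vertex of $C(X,A)$ is of lc type. Then $-K_X\equiv G+cA$ for an effective $\bQ$-divisor $G$ and a rational number $c\geq0$. If the neighborhood is of klt type, then we may take $c>0$, and $H^1(X,\cO_X)=0$.
\end{lem}

\begin{proof}
Put $W=\Spec_X\bigoplus_{j\geq0}\cO_X(jA)$. The birational morphism $\pi\colon W\to C(X,A)$ contracts the zero section $X$, which is a Cartier divisor with normal bundle $-A$. Let $\Delta$ be an lc boundary near the vertex. We write
$$K_W+\pi_*^{-1}\Delta+(1-c)X=\pi^*(K_{C(X,A)}+\Delta).$$
Then $c\geq0$, and $c>0$ in the klt case. Restriction to $X$ gives $K_X+G+cA\equiv0$ with $G=(\pi_*^{-1}\Delta)|_X$. In the klt case the cone is Cohen--Macaulay at the vertex (\cite[Theorem 5.22]{km}). Its second local cohomology at the vertex therefore vanishes, and the part of degree zero is $H^1(X,\cO_X)$.
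\end{proof}

\subsection{Limits of polarized surfaces}

\begin{defn}[Family, limit]\label{defn-family}
A \emph{polarized surface} $(X,A)$ is a normal projective surface with an ample $\bQ$-line bundle. A \emph{family of polarized surfaces} is a flat projective morphism $\cX\to B$ to a variety, with a relatively ample $\bQ$-line bundle, whose closed fibers are polarized surfaces. These fibers are its \emph{members}.

We call $(X,A)$ a \emph{limit} of $\cX$ if there is a family over a smooth curve such that one fiber is $(X,A)$ and all the other fibers are isomorphic to members of $\cX$. In particular, every member is a limit.
\end{defn}

We say that a set of closed points of an irreducible variety is \emph{large} if it is not contained in a countable union of proper Zariski closed subsets. If a countable union of sets is large, then one of the sets is large.

\begin{lem}\label{lem-limit}
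Let $\cX\to B$ and $\cX'\to B'$ be families of polarized rational surfaces, where $B'$ is irreducible. Suppose that the members of $\cX'$ over a large subset of $B'$ are limits of $\cX$. Then every limit of $\cX'$ is a limit of $\cX$.
\end{lem}

\begin{proof}
For each point of the large subset, choose a family over a curve as in Definition \ref{defn-family}. There is $k_0>0$ such that, for a Zariski dense set of these points, $k_0$ times the polarization of the chosen family is a line bundle.

Let $\cX''$ be a family over a curve that exhibits $(X,A)$ as a limit of $\cX'$. Take a multiple $k$ of $k_0$ such that $k$ times the polarizations of $\cX$, $\cX'$, and $\cX''$ are line bundles that are very ample and have no higher cohomology on every fiber. Let $W$ (resp.~$W'$) be the subset of the Hilbert scheme formed by the members of $\cX$ (resp.~$\cX'$), embedded by these complete linear systems with respect to all bases. Both sets are constructible and invariant under the projective linear group. The set $W'$ is the image of the frame bundle over $B'$. The frames over a dense subset of $B'$ map into $\overline W$, so $W'\subset\overline W$. Hence the Hilbert point of $X$ lies in $\overline{W'}\subset\overline W$. Since $W$ is constructible, there is a morphism from a smooth pointed curve $(T,o)$ to $\overline W$ that sends $o$ to this Hilbert point and $T\setminus\{o\}$ into $W$. The pullback of the universal family, polarized by $\frac1k\cO(1)$, shows that $(X,A)$ is a limit of $\cX$.
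\end{proof}

\subsection{Looijenga pairs}

A \emph{Looijenga pair} $(Y,D)$ consists of a smooth projective rational surface $Y$ and a member $D\in|-K_Y|$ that is a rational curve with one node or a cycle of smooth rational curves. A \emph{corner blow-up} of $(Y,D)$ is a finite sequence of blow-ups at nodes of the boundary, where the new boundary is the reduced total transform. Any two corner blow-ups are dominated by a third.

An \emph{internal $(-1)$-curve} is a $(-1)$-curve not contained in $D$. It meets $D$ transversally at one smooth point, and its contraction gives a Looijenga pair. Conversely, blowing up a smooth point of $D$ and taking the strict transform of $D$ gives a Looijenga pair.

Let $q(Y,D)$ be the topological Euler number of $Y\setminus D$. It is unchanged by corner blow-ups, and it drops by one when an internal $(-1)$-curve is contracted. For a component $D_j$ of $D$, we write $D_j^\circ$ for the complement in $D_j$ of the nodes of $D$.

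\begin{defn}[Standard family]
Let $(\overline Y,\overline D)$ be a smooth projective toric surface with its toric boundary. Let $\overline D_{j_1},\dots,\overline D_{j_q}$ be components of $\overline D$, with repetitions allowed, and put $B=\prod_{i=1}^q\overline D_{j_i}^\circ$. For $b=(x_1,\dots,x_q)\in B$, we construct $(Y_b,D_b)$ by $q$ successive blow-ups. The $i$-th center is the point over $x_i$ on the strict transform of $\overline D_{j_i}$. The resulting smooth family of Looijenga pairs over $B$, together with a $\bQ$-line bundle on its total space, is called a \emph{standard family of length $q$}.
\end{defn}

Every member satisfies $q(Y_b,D_b)=q$. Every $\bQ$-line bundle on a member extends to the total space. A corner blow-up of a member extends to the whole family, and the result is a standard family of the same length.

\begin{thm}[{\cite[Proposition 1.3]{ghk}}]\label{thm-ghk}
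Every Looijenga pair has a corner blow-up that is a member of a standard family.
\end{thm}

In particular, $q(Y,D)\geq0$. If $q(Y,D)=0$, then a corner blow-up of $(Y,D)$ is a toric pair, and hence so is $(Y,D)$. If $q(Y,D)>0$, then a corner blow-up contains an internal $(-1)$-curve.

\begin{lem}\label{lem-persist}
Consider a smooth family of Looijenga pairs with a $\bQ$-line bundle over a smooth variety. Suppose that the fiber $(Y_{b_0},D_{b_0},L_{b_0})$ is isomorphic to a member of a standard family $\Sigma$. Then the same holds for all fibers over an analytic neighborhood of $b_0$.
\end{lem}

\begin{proof}
By the stability of $(-1)$-curves (\cite{kodaira}), the sequence of contractions $Y_{b_0}\to\overline Y$ extends over an analytic neighborhood of $b_0$. On each fiber it contracts internal $(-1)$-curves, which meet the same components of the boundary as on $Y_{b_0}$. The resulting Looijenga pair has $q=0$, so it is toric. Its boundary components have the same self-intersection numbers as those of $\overline D$, so it is isomorphic to $(\overline Y,\overline D)$. Finally, $L_b$ is determined by its degrees on the components of $D_b$ and on the total transforms of the exceptional curves. These degrees are locally constant in $b$.
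\end{proof}

\begin{defn}[Admissible triple]
An \emph{admissible triple} $(Y,D,L)$ is a Looijenga pair with a nef $\bQ$-divisor $L$ such that $L^2>0$ and $L\cdot D>0$.
\end{defn}

\begin{thm}[{\cite[Theorem III.1]{harbourne}}]\label{thm-harbourne}
Let $Y$ be a smooth projective rational surface with $|-K_Y|\neq\emptyset$. Let $F$ be a nef Cartier divisor with $-K_Y\cdot F\geq2$. Then $F$ is base point free and $H^1(Y,F)=0$.
\end{thm}

Thus, for an admissible triple, $L$ is semi-ample and big. For sufficiently divisible $k$, we call the polarized surface
$$\Bigl(\Proj\bigoplus_{j\geq0}H^0(Y,jkL),\ \tfrac1k\cO(1)\Bigr)$$
the \emph{ample model} of the triple. It does not change if we pull $L$ back to a corner blow-up.

Let $\Pi$ be a smooth family of Looijenga pairs with a $\bQ$-line bundle over a variety $B$. By Theorem \ref{thm-harbourne} and cohomology and base change, the sections of $kL$ on an admissible fiber extend to nearby fibers and generate $kL$ there. Hence the admissible fibers lie over a Zariski open subset $B^\circ\subset B$. Over $B^\circ$, the direct images of all $jkL$ are locally free and commute with base change. So the ample models form a family of polarized surfaces, which we denote by
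$$\cX_\Pi\longrightarrow B^\circ.$$

The following lemma tells us which exceptional curve to move.

\begin{lem}\label{lem-decomp}
Let $(Y,D)$ be a Looijenga pair with $q(Y,D)>0$ and let $L$ be a nef $\bQ$-divisor on $Y$. After replacing $(Y,D)$ by a corner blow-up and $L$ by its pullback, we can write
$$L\sim_{\bQ}M+G,$$
where $G$ is an effective $\bQ$-divisor supported on $D$, $M$ is nef, and $M\cdot E=0$ for some internal $(-1)$-curve $E$.
\end{lem}

\begin{proof}
The conclusion is preserved by further corner blow-ups, since an internal $(-1)$-curve avoids the nodes of $D$. If $L$ is $\bQ$-linearly equivalent to an effective divisor supported on $D$, then we take $M=0$ and find $E$ by Theorem \ref{thm-ghk}. We refer to this as the trivial case.

We use induction on $\rho(Y)$. Every $K_Y$-negative extremal ray is spanned by a curve $C$ with $-K_Y\cdot C\in\{1,2,3\}$. Hence the ratios $(L\cdot C)/(-K_Y\cdot C)$ attain a minimum $\tau\in\bQ_{\geq0}$. By the cone theorem, $L+\tau K_Y\sim_{\bQ}L-\tau D$ is nef, and it suffices to prove the lemma for this divisor. So we may assume that $L\cdot R=0$ for a $K_Y$-negative extremal ray $R$.

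If $R$ is spanned by an internal $(-1)$-curve, we take $M=L$. If $R$ is spanned by a $(-1)$-curve in $D$, then its contraction is the inverse of a corner blow-up, and $L$ is the pullback of a nef $\bQ$-divisor. We apply the induction hypothesis and pass to a common corner blow-up. If $Y=\bP^2$, then $L\sim_{\bQ}0$ and we are in the trivial case.

It remains to treat the case where $Y$ is a $\bP^1$-bundle over $\bP^1$ and $R$ is spanned by a fiber. Let $F$ be the fiber through a node of $D$. Then $L\sim_{\bQ}cF$ with $c\geq0$. If $F\subset D$, we are in the trivial case. Otherwise we blow up the node. The strict transform of $F$ is then an internal $(-1)$-curve on which $L$ has degree zero, and we take $M=L$.
\end{proof}

\section{Minimal model program along an anticanonical cycle}\label{sec-mmp}

The goal of this section is Theorem \ref{thm-slide}. We fix the following data.
\begin{itemize}
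\item A Looijenga pair $(Y,D)$ with $D=D_1+\cdots+D_N$ in cyclic order and $N\geq3$. Indices are taken modulo $N$.
\item A nef $\bQ$-divisor $M$ on $Y$, and rational numbers $g_1,\dots,g_N\geq0$.
\end{itemize}
For $x\in D_1^\circ$, let $\pi_x\colon Y_x\to Y$ be the blow-up at $x$ and let $D_x=\sum_jD_{j,x}$ be the strict transform of $D$. We put
$$L_x:=\pi_x^*M+\sum_jg_jD_{j,x}.$$
We assume throughout this section that \emph{$(Y_x,D_x,L_x)$ is admissible for general $x$}.

\subsection{Models}
Let $o$ be the node $D_1\cap D_2$, and let $t$ be a coordinate on $D_1^\circ\cup\{o\}\cong\bA^1$ vanishing at $o$. Let $T\subset\bA^1$ be an open neighborhood of $o$ such that $L_x$ is nef for all $x\in T\setminus\{o\}$. We will shrink $T$ around $o$ without changing notation.

Let $\cY^1$ be the blow-up of $Y\times T$ along the curve $\{(x,x)\mid x\in T\}$. It is smooth over $T$, and its fiber over $x\neq o$ is $Y_x$. Let $\cD_j$ be the strict transform of $D_j\times T$ and let $\cM$ be the pullback of $M$. We put
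$$\cD:=\sum_j\cD_j,\qquad\cL:=\cM+\sum_jg_j\cD_j.$$
We use the same letters for strict transforms under small birational maps.

\begin{defn}[Model]
A \emph{model} is a projective morphism $f\colon\cY\to T$ from a normal $\bQ$-factorial threefold, with a small birational map $\cY^1\dashrightarrow\cY$ over $T$, such that
\begin{itemize}
\item the map is an isomorphism over $T\setminus\{o\}$ and induces an isomorphism $\cY^1\setminus\cD\cong\cY\setminus\cD$, and
\item $(\cY,V)$ is plt, where $V:=f^*o$ is the special fiber.
\end{itemize}
\end{defn}

Clearly $\cY^1$ is a model. Let $\omega$ be a rational $2$-form on $Y$ with divisor $-D$. The $3$-form $\omega\wedge dt/t$ has divisor $-\cD-V$ on $\cY^1$, and therefore on every model. Thus
$$K_{\cY}+\cD+V\sim0,\qquad V\sim0,$$
and $(\cY,\cD+V)$ is crepant birational to the log smooth pair $(Y\times T,\,D\times T+Y\times\{o\})$. In particular, $(\cY,\cD+V)$ is lc.

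\begin{lem}\label{lem-fiber}
Let $\cY$ be a model. Put $\Theta_j=\cD_j|_V$ and $\Theta=\sum_j\Theta_j$. Then the following statements hold.
\begin{enumerate}
\item $V$ is a klt surface and $\Theta$ is reduced. There are a corner blow-up $(\widetilde Y,\widetilde D)$ of $(Y,D)$ and a birational morphism $\mu\colon\widetilde Y\to V$ such that $\mu^{-1}(\Theta)=\widetilde D$ and $\mu$ is an isomorphism over $V\setminus\Theta$.
\item The restriction $\Pic(\cY)_{\bQ}\to\Pic(V)_{\bQ}$ is surjective, and $\Theta$ is a cycle of $N+1$ curves.
\item Exactly one $\Theta_j$ is reducible. It is a connected curve $C'+C''$ with
$$\cD_{j-1}\cdot C'=\cD_{j+1}\cdot C''=1,\qquad\cD_{j+1}\cdot C'=\cD_{j-1}\cdot C''=0.$$
\item Every curve $C\subset V$ with $\cL\cdot C<0$ is $C'$ or $C''$, and it has negative self-intersection number on $V$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $(\cY,V)$ is plt, $V$ is normal (\cite[Proposition 5.51]{km}). Since $V$ is Cartier, $\cY$ is smooth at the smooth points of $V$. By adjunction, $V$ is klt and $(V,\Theta)$ is lc. Hence the integral divisor $\Theta$ is reduced. We have $V\setminus\Theta=Y\setminus D$, and taking the residue of $\omega\wedge dt/t$ shows that $\omega$ has divisor $-\Theta$ on $V$. So each component of $\Theta$ has discrepancy $-1$ with respect to $(Y,D)$. Such divisors appear on a corner blow-up $\widetilde Y$ (\cite[Lemma 2.45]{km}). Then $V\dashrightarrow\widetilde Y$ contracts no curve, so its inverse $\mu$ is a morphism by Zariski's main theorem. Since $\mu$ identifies $\widetilde Y\setminus\widetilde D$ with $V\setminus\Theta$, the remaining assertions follow.

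(2) Let $r$ be the number of components of $\Theta$. The surface $V$ is $\bQ$-factorial, so (1) gives
$$\rho(V)=\rho(Y)+r-N.$$
The Picard group of a general fiber has rank $\rho(Y)+1$ and is generated by restrictions of divisors on $\cY$. Intersection numbers on the fibers are constant. Hence the image of $\Pic(\cY)_{\bQ}$ in $\Pic(V)_{\bQ}$ has dimension at least $\rho(Y)+1$.

On the other hand, $V$ is a rational surface with rational singularities, so $H^2(V,\cO_V)=0$. Every line bundle on $V$ therefore extends to all infinitesimal neighborhoods of $V$. By the Grothendieck existence theorem, it extends to $\cY\times_T\Spec\bC[[t]]$. Restriction to the geometric generic fiber preserves intersection numbers, so $\rho(V)\leq\rho(Y)+1$. This proves the surjectivity and $r=N+1$. The curve $\Theta$ is a cycle because it is obtained from $\widetilde D$ by contracting disjoint chains to distinct points.

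(3) The curves $\Theta_1,\dots,\Theta_N$ are nonempty and have no common components. Each is connected because the general fiber of $\cD_j\to T$ is connected. By (2), exactly one $\Theta_j$ is reducible, and it consists of two adjacent components. Since the cycle has length at least four, $\Theta_j$ has two distinct neighbors. One of them meets only $C'$ and the other meets only $C''$. Now $\Theta_j\cdot\Theta_{j\pm1}=D_{j,x}\cdot D_{j\pm1,x}=1$. So the neighbors are $\Theta_{j-1}$ and $\Theta_{j+1}$, and we get (3) after labeling $C'$ and $C''$ suitably.

(4) Let $\Gamma\subset V$ be a curve not contained in $\Theta$, and pick a point $y\in\Gamma\setminus\cD$. Let $\cA$ be an ample divisor on $\cY^1$. For rational $\epsilon>0$, the divisor $\cM+\epsilon\cA$ on $\cY^1$ is ample over the affine curve $T$. So it is $\bQ$-linearly equivalent to an effective divisor that avoids $y$. The strict transform of this divisor on $\cY$ does not contain $\Gamma$. Letting $\epsilon\to0$, we get $\cM\cdot\Gamma\geq0$ on $\cY$. As $g_j\geq0$, we have $\cL\cdot\Gamma\geq0$. Moreover, $\cL\cdot\Theta_i=L_x\cdot D_{i,x}\geq0$ for every $i$. Hence a curve $C$ with $\cL\cdot C<0$ is $C'$ or $C''$.

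Finally, $\cL$ is big on the general fiber, $T$ is affine, and $V\sim0$. Thus $\cL$ is $\bQ$-linearly equivalent to an effective divisor that does not contain $V$. Its restriction to $V$ is effective and has negative degree on $C$, so $C^2<0$.
\end{proof}

\subsection{Existence of flips}

\begin{lem}\label{lem-flip}
Let $\cY$ be a model and let $C\subset V$ be a curve with $\cL\cdot C<0$. Let $\cF$ be the component of $\cD$ containing $C$, and let $\cF'$ be the neighboring component with $\cF'\cdot C=1$. After shrinking $T$, there is a flip $\cY\dashrightarrow\cY^+$ of $C$ with the following properties.
\begin{enumerate}
\item $\cY^+$ is a model.
\item The flipped locus is an irreducible curve $C^+\subset\cF'$, and $\cF\cdot C^+=1$.
\item The number $k:=-\cF\cdot C$ is positive, and every $\bQ$-divisor $P$ on $\cY$ satisfies
$$P\cdot C^+=-\frac1k\,P\cdot C.$$
\end{enumerate}
\end{lem}

\begin{proof}
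The components $\cF$ and $\cF'$ exist by Lemma \ref{lem-fiber}.

\begin{stepA}
In this step we choose a boundary. For a small rational number $\epsilon>0$, put
$$\Delta:=(1-\epsilon)(\cD-\cF').$$
The pair $(\cY,\cD+V)$ is lc, $(\cY,V)$ is plt, and $\Delta\leq(1-\epsilon)\cD$. Hence $(\cY,\Delta+V)$ is plt, and both $(\cY,\Delta)$ and $(V,\Delta|_V)$ are klt. We have
$$(K_{\cY}+\Delta)\cdot C=-1-\epsilon(\cD-\cF')\cdot C<0.$$
\end{stepA}

\begin{stepA}
In this step we contract $C$. Since $C^2<0$ on $V$, the curve $C$ spans an extremal ray of $\overline{\rm NE}(V)$ that contains no other curve. By the contraction theorem for $(V,\Delta|_V)$, there is a base point free line bundle $H_V$ on $V$ that has degree zero on $C$ and on no other curve, and such that $H_V-(K_V+\Delta|_V)$ is ample. By Lemma \ref{lem-fiber} (2), after passing to a multiple we may assume that $H_V$ is the restriction of a line bundle $H$ on $\cY$. The Kawamata--Viehweg vanishing theorem gives $H^1(V,H_V)=0$. So, after shrinking $T$, the sections of $H_V$ lift to $\cY$ and $H$ is base point free. Let $\varphi\colon\cY\to\cZ$ be the contraction over $T$ defined by $H$.

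Suppose that $\varphi$ contracts curves in infinitely many fibers. Then the geometric generic fiber contains a curve of $H$-degree zero. Its specialization to $V$ is a positive multiple of $C$, so it has negative $\cL$-degree. This contradicts the nefness of $L_x$. After shrinking $T$ again, the exceptional locus of $\varphi$ is therefore $C$. Thus $\varphi$ is a flipping contraction for $(\cY,\Delta)$.
\end{stepA}

\begin{stepA}
In this step we complete the proof. The flip $\cY^+\to\cZ$ exists by \cite[Corollary 1.4.1]{bchm}, and $\cY^+$ is $\bQ$-factorial (\cite[Proposition 3.37]{km}). Since $V\sim0$, it is also the flip for $(\cY,\Delta+V)$. Let $V^+$ be the new special fiber. By \cite[Lemma 3.38]{km}, $(\cY^+,\Delta+V^+)$ is plt, and hence so is $(\cY^+,V^+)$.

Every $\bQ$-divisor on $\cY$ is $\bQ$-linearly equivalent to a rational multiple of $K_{\cY}+\Delta$ plus a pullback from $\cZ$. Hence, for each flipped curve $C^+$, there is $\lambda>0$ such that $P\cdot C^+=-\lambda\,P\cdot C$ for all $P$. In particular $\cF'\cdot C^+<0$, so every flipped curve lies in $\cF'$. It follows that $\cY^+\setminus\cD\cong\cY\setminus\cD$, which proves (1).

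The curve $\cD|_{V^+}$ consists of the flipped curves and the strict transforms of the $N$ components of $\Theta$ other than $C$. By Lemma \ref{lem-fiber} (2) for $\cY^+$, there is exactly one flipped curve. The component of $\cF|_V$ other than $C$ meets $C$, so its strict transform meets $C^+$. By Lemma \ref{lem-fiber} (3) for $\cY^+$, we have $\cF\cdot C^+=1$. This proves (2). Taking $P=\cF$ gives $\lambda k=1$, which proves (3). \qedhere
\end{stepA}
\end{proof}

\subsection{Termination}
The boundary $\Delta$ changes from one flip to the next, so we cannot appeal to the termination of threefold log flips. We use the condition $L_x\cdot D_x>0$ instead.

\begin{thm}\label{thm-termination}
There is a model $\cY$ such that $\cL|_V$ is nef.
\end{thm}

\begin{proof}
Suppose not. By Lemma \ref{lem-flip}, we get arbitrarily long sequences of models
$$\cY^1\dashrightarrow\cY^2\dashrightarrow\cY^3\dashrightarrow\cdots,$$
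where the $i$-th map is the flip of a curve $C_i$ with $\cL\cdot C_i<0$. List the components of $\cD$ in cyclic order as an $N$-periodic sequence $\cF_1,\cF_2,\dots$. We choose the starting point and the direction so that $C_1\subset\cF_1$ and $\cF_2\cdot C_1=1$.

We claim that $C_i\subset\cF_i$ and $\cF_{i+1}\cdot C_i=1$ for all $i$. Assume this for some $i$. By Lemma \ref{lem-flip}, the flipped curve satisfies
$$C_i^+\subset\cF_{i+1},\qquad\cF_i\cdot C_i^+=1,\qquad\cL\cdot C_i^+>0.$$
By Lemma \ref{lem-fiber} (3) and (4), the special fiber of $\cF_{i+1}$ on $\cY^{i+1}$ is $C_i^++C_{i+1}$, and $\cF_{i+2}\cdot C_{i+1}=1$. This proves the claim.

Let $F_i$ be the restriction of $\cF_i$ to a general fiber $Y_x$. We put
$$b_i:=-F_i^2\in\bZ,\quad\ell_i:=L_x\cdot F_i\geq0,\quad k_i:=-\cF_i\cdot C_i>0,\quad a_i:=-\cL\cdot C_i>0.$$
For any $\bQ$-divisor $P$, we have $P\cdot(C_i^++C_{i+1})=P\cdot F_{i+1}$. So Lemma \ref{lem-flip} (3) gives
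$$P\cdot C_{i+1}=P\cdot F_{i+1}+\frac1{k_i}\,P\cdot C_i.$$
Taking $P=\cF_{i+1}$ and $P=\cL$, we obtain
\begin{equation}\label{eq-rec}
k_{i+1}=b_{i+1}-\frac1{k_i},\qquad a_{i+1}=\frac{a_i}{k_i}-\ell_{i+1}.
\end{equation}

Define positive numbers $p_i$ by $p_1=1$ and $p_{i+1}=k_ip_i$. Since $\cY^1$ is smooth, $p_2=k_1$ is an integer. The first relation in \eqref{eq-rec} reads $p_{i+2}=b_{i+1}p_{i+1}-p_i$. Hence every $p_i$ is an integer, and so $p_i\geq1$. The second relation now gives
$$p_{i+1}a_{i+1}=p_ia_i-p_{i+1}\ell_{i+1}\leq p_ia_i-\ell_{i+1}.$$
Any $N$ consecutive numbers $\ell_i$ add up to $L_x\cdot D_x$. Therefore
$$0<p_{rN+1}\,a_{rN+1}\leq a_1-r\,(L_x\cdot D_x)$$
for every $r\geq1$. This is impossible because $L_x\cdot D_x>0$.
\end{proof}

\begin{thm}\label{thm-slide}
There are a corner blow-up $(\widetilde Y,\widetilde D)$ of $(Y,D)$ and a $\bQ$-divisor $\widetilde L$ such that $(\widetilde Y,\widetilde D,\widetilde L)$ is admissible and its ample model is a limit of the family of ample models of the triples $(Y_x,D_x,L_x)$.
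\end{thm}

\begin{proof}
Take $f\colon\cY\to T$ as in Theorem \ref{thm-termination} and $\mu\colon\widetilde Y\to V$ as in Lemma \ref{lem-fiber}. Put $\widetilde L=\mu^*(\cL|_V)$. It is nef, and
$$\widetilde L^2=L_x^2>0,\qquad\widetilde L\cdot\widetilde D=\cL\cdot\Theta=L_x\cdot D_x>0.$$
So the triple is admissible. Let $k$ be sufficiently divisible. By Theorem \ref{thm-harbourne}, $k\cL|_V$ is base point free and
$$H^1(V,jk\cL|_V)\subset H^1(\widetilde Y,jk\widetilde L)=0\qquad(j\geq0).$$
The same statements hold on the other fibers of $f$. Hence $k\cL$ is $f$-free, and the sheaves $f_*\cO_{\cY}(jk\cL)$ are locally free and commute with base change. The relative $\Proj$ of their direct sum is the required family.
\end{proof}

\section{Toric degenerations}\label{sec-toric}

\subsection{Proof of main result}
We first treat Looijenga pairs.

\begin{thm}\label{thm-looijenga}
Let $\Sigma$ be a standard family that has an admissible member. Then some limit of $\cX_\Sigma$ is a normal toric surface.
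\end{thm}

\begin{proof}
We use induction on the length $q$ of $\Sigma$. If $q=0$, then the only member is toric, and so is its ample model. Assume $q>0$.

\begin{stepB}
In this step we choose the point to be moved. Take an admissible member $(Y',D',L')$ of $\Sigma$. Replacing $\Sigma$ by a corner blow-up does not change $\cX_\Sigma$. So, by Lemma \ref{lem-decomp}, we may assume that there is a contraction $\pi\colon(Y',D')\to(Y,D)$ of an internal $(-1)$-curve such that
$$L'\sim_{\bQ}\pi^*M+\sum_jg_jD'_j,$$
where $M$ is nef on $Y$ and $g_j\geq0$. After further corner blow-ups, we may assume that $D$ has at least three components and, by Theorem \ref{thm-ghk}, that $(Y,D)$ is a member $(Y_{b_0},D_{b_0})$ of a standard family. Let $B$ be the base of this family. Its length is $q-1$. We label the components so that $\pi$ is the blow-up of a point $x_0\in D_1^\circ$, and we extend $M$ to $\bQ$-line bundles $M_b$ over $B$.
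\end{stepB}

\begin{stepB}
In this step we construct an auxiliary family. The pairs $(b,x)$ with $b\in B$ and $x\in D_{1,b}^\circ$ form a smooth irreducible variety. Let $\Pi$ be the family over this variety whose fiber at $(b,x)$ is the blow-up $Y_{b,x}$ of $Y_b$ at $x$, with the strict transform of $D_b$ and the divisor
$$L_{b,x}=\pi_x^*M_b+\sum_jg_jD_{j,b,x}.$$
Its fiber at $(b_0,x_0)$ is $(Y',D',L')$. Hence the general fiber is admissible. By Lemma \ref{lem-persist}, the members of $\cX_\Pi$ over an analytic neighborhood of $(b_0,x_0)$ are members of $\cX_\Sigma$. Such a neighborhood is large. By Lemma \ref{lem-limit}, every limit of $\cX_\Pi$ is a limit of $\cX_\Sigma$.
\end{stepB}

\begin{stepB}
In this step we apply the MMP. Since $M_{b_0}$ is nef, $M_b$ is nef for very general $b$. So, for very general $b$, the data $(Y_b,D_b)$, $M_b$, and $g_1,\dots,g_N$ satisfy the assumptions of Section \ref{sec-mmp}. Theorem \ref{thm-slide} gives an admissible triple $(\widetilde Y_b,\widetilde D_b,\widetilde L_b)$ on a corner blow-up of $(Y_b,D_b)$ whose ample model is a limit of $\cX_\Pi$.

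There are only countably many choices for the sequence of corner blow-ups and the class of $\widetilde L_b$. Hence one choice occurs for a large set of points $b$. This choice defines a standard family $\Sigma'$ over $B$ of length $q-1$. By Lemma \ref{lem-limit}, every limit of $\cX_{\Sigma'}$ is a limit of $\cX_\Pi$, and therefore of $\cX_\Sigma$. The induction hypothesis for $\Sigma'$ completes the proof. \qedhere
\end{stepB}
\end{proof}

\begin{lem}\label{lem-start}
Let $S$ be a smooth projective rational surface and let $L$ be an ample line bundle with $K_S\cdot L<0$. Then $(S,L)$ is joined, by finitely many families of smooth polarized surfaces over irreducible bases, to a polarized surface $(Y,L_Y)$ such that $Y$ underlies a Looijenga pair.
\end{lem}

\begin{proof}
The surface $S$ is $\bP^2$ or an iterated blow-up of a Hirzebruch surface. We deform the Hirzebruch surface to $\mathbb F_0$ or $\mathbb F_1$ and move the centers of the blow-ups to general position. The line bundle $L$ extends, and it stays ample on the general fiber. Since $\bP^1\times\bP^1$ is toric, we may thus assume that $S$ is the blow-up of $\bP^2$ at $n\geq0$ distinct points.

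The configurations of $n$ distinct points on whose blow-up the class $L$ is ample form a nonempty Zariski open subset of $(\bP^2)^n$. Let $Y$ be the blow-up at $n$ very general points of a nodal cubic, and let $D$ be the strict transform of the cubic. It is enough to show that $L$ is ample on $Y$.

We have $L^2>0$ and $L\cdot D>0$. The class $L$ has positive degree on the pullback of a line. By the Hodge index theorem, it has positive degree on every curve of nonnegative self-intersection. Let $C\neq D$ be a curve with $C^2<0$. Since $K_Y\cdot C\leq0$, either $C$ is a $(-1)$-curve or $C$ is disjoint from $D$. The second case does not occur, because $\Pic(Y)\to\Pic(D)$ is injective for very general points. A $(-1)$-curve deforms to the blow-up at a general configuration, where $L$ is ample, so $L\cdot C>0$. We conclude by the Nakai--Moishezon criterion.
\end{proof}

\begin{thm}\label{thm-main}
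Let $S$ be a smooth projective surface and let $L$ be an ample line bundle on $S$. Then the following conditions are equivalent.
\begin{enumerate}
\item $S$ is rational and $K_S\cdot L<0$.
\item There is a family of polarized surfaces over a smooth connected curve such that one fiber is $(S,L)$ and some fiber is a normal toric surface.
\item There is a family of polarized surfaces over a smooth connected curve such that one fiber is $(S,L)$ and some fiber $(X,A)$ has a cone $C(X,kA)$ of klt type.
\end{enumerate}
\end{thm}

\begin{proof}
Assume (1). Take $(Y,L_Y)$ as in Lemma \ref{lem-start}, with its anticanonical cycle $D$. The triple $(Y,D,L_Y)$ is admissible, and its ample model is $(Y,L_Y)$. By Theorem \ref{thm-ghk}, $(Y,L_Y)$ is a member of $\cX_\Sigma$ for some standard family $\Sigma$. By Theorem \ref{thm-looijenga}, $\cX_\Sigma$ has a normal toric limit $(X,A)$.

Let $k$ be sufficiently divisible. We embed $X$, the members of $\cX_\Sigma$, and the members of the families in Lemma \ref{lem-start} by $k$ times their polarizations. Each smooth member $S'$ is rational and satisfies
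$$H^1(S',\cO_{S'}(1))=H^2(S',\cO_{S'})=H^2(S',T_{S'})=0.$$
The Euler sequence and the normal bundle sequence then give $H^1(S',N_{S'})=0$. So $S'$ is a smooth point of the Hilbert scheme. Therefore $S$ and $Y$ lie on the same irreducible component $\mathcal H$, and on no other component. The base of $\cX_\Sigma$ is irreducible, so $\mathcal H$ contains all the members of $\cX_\Sigma$, and hence also $X$. Join the points of $S$ and $X$ by an irreducible curve in $\mathcal H$, normalize this curve, and remove the finitely many points whose fibers are not normal. This gives (2).

The cone over a polarized normal toric surface is a normal affine toric variety, which is of klt type. Hence (2) implies (3).

Assume (3). By Lemma \ref{lem-cone}, we have $K_X\cdot A<0$ and $H^1(X,\cO_X)=0$. For a normal surface, $K_X\cdot A$ is determined by the Hilbert polynomial, as one sees from the genus of a general hyperplane section. Hence $K_S\cdot L<0$, and all plurigenera of $S$ vanish. By semicontinuity, the general fiber has irregularity zero. The irregularity is constant on the smooth fibers, so $H^1(S,\cO_S)=0$. By Castelnuovo's criterion, $S$ is rational. This proves (1).
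\end{proof}

\subsection{Proofs of corollaries}

\begin{cor}\label{cor-plane}
Let $S$ be a blow-up of $\bP^2$ at distinct points and let $L=dH-\sum_im_iE_i$ be an ample divisor on $S$. Then $(S,L)$ satisfies Theorem \ref{thm-main} {\rm (2)} if and only if $\sum_im_i<3d$.
\end{cor}

\begin{proof}
We have $K_S\cdot L=-3d+\sum_im_i$.
\end{proof}

\begin{cor}\label{cor-cone}
Let $S$ be a smooth projective rational surface and let $L$ be an ample line bundle with $K_S\cdot L<0$. Then, for every sufficiently divisible $k>0$, the cone $C(S,kL)$ and a normal affine toric threefold are fibers of a flat family of cones over a smooth connected curve.
\end{cor}

\begin{proof}
Let $f\colon\cX\to T$ be a family as in Theorem \ref{thm-main} (2), with polarization $\cA$. For sufficiently divisible $k$, the sheaves $f_*\cO_{\cX}(jk\cA)$ with $j\geq0$ are locally free and commute with base change. We take the relative spectrum of their direct sum.
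\end{proof}

\section{Examples}\label{sec-examples}

We first give an explicit toric degeneration whose cone is $\bQ$-factorial.

\begin{thm}\label{thm-quotient}
Let $S$ be the blow-up of $\bP^2$ at $n\geq3$ distinct points that are not collinear, and put $L=nH-\sum_iE_i$. Then $L$ is ample, and there is a flat family of cones over $\bA^1$ whose fiber over any $t\neq0$ is $C(S,L)$ and whose fiber over $0$ is $\frac1{n(n-1)}(1,n-1,n)$.
\end{thm}

\begin{proof}
We have $L^2=n^2-n>0$ and $L\cdot E_i=1$. Let $C$ be the strict transform of an irreducible plane curve of degree $d$ with multiplicities $m_i\leq d$ at the points. Then $L\cdot C=\sum_i(d-m_i)\geq0$, and equality would force the curve to be a line through all the points. Hence $L$ is ample.

Choose affine coordinates $x,y$ such that all the points lie in $\bA^2$ and have distinct $x$-coordinates. Their ideal is
$$I=(p(x),\,y-h(x)),$$
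where $p$ is monic of degree $n$ and $\deg h<n$. Then
$$R_k:=H^0(S,kL)=\{g\in I^k\mid\deg g\leq nk\}.$$
Give $x$ weight $1$ and $y$ weight $n$. For a subspace $U\subset\bC[x,y]$, let $\gr U$ be the span of the parts of highest weight of the elements of $U$. The ideal $\gr I^k$ contains $(x^n,y)^k$. Both ideals have colength $n\binom{k+1}2$, so they are equal. Hence $\gr R_k$ is contained in
$$W_k:=\operatorname{span}\{x^ay^b\mid a,b\geq0,\ a+nb\geq nk,\ a+b\leq nk\}.$$
Every monomial outside $(x^n,y)^k$ has degree less than $nk$. Therefore
$$\dim W_k=\binom{nk+2}2-n\binom{k+1}2\leq\dim R_k,$$
and so $\gr R_k=W_k$.

Put $(u,v,w)=(a+nb-nk,\ a,\ nk-a-b)$. Then $u+w=(n-1)b$, so the inequality $b\geq0$ follows from $u,w\geq0$. Thus the monomials in $W_k$ correspond bijectively to the triples $(u,v,w)\in\bZ_{\geq0}^3$ with
$$u+(n-1)v+nw=n(n-1)k.$$
The correspondence is additive. Hence $\bigoplus_kW_k$ is the coordinate ring of $\frac1{n(n-1)}(1,n-1,n)$.

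The Rees algebra of the weight filtration on $\bigoplus_kR_k$ is a torsion free $\bC[t]$-algebra, graded by $k$, whose part of degree zero is $\bC[t]$. Its fiber at $t=0$ is $\bigoplus_kW_k$, and its other fibers are $\bigoplus_kR_k$. It is finitely generated because $\bigoplus_kW_k$ is finitely generated and the weights are nonnegative. Its spectrum is the required family.
\end{proof}

The next example answers Question \ref{ques-klt}.

\begin{exam}\label{exam-nonlc}
In Theorem \ref{thm-quotient}, the special fiber is a $\bQ$-factorial klt singularity, and the vertices of the fibers form a section over $\bA^1$. By Lemma \ref{lem-cone}, the other fibers are not of lc type at their vertices whenever $-K_S$ is not numerically equivalent to an effective $\bQ$-divisor. This happens in the following two cases.

\begin{itemize}
\item Let the points be the $16$ points of $\{0,1,2,3\}^2\subset\bA^2$. They are the transversal intersection of two quartics, so $F=4H-\sum_iE_i$ is base point free. We have $-K_S\cdot F=-4$. Hence $\frac1{240}(1,15,16)$ deforms to an isolated singularity that is not of lc type.

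\item Let the points be very general and let $n\geq10$. Let $S_9$ be the blow-up at the first nine points, and let $D\subset S_9$ be the strict transform of the smooth cubic through them. Then $D^2=0$, and $\Pic(S_9)\to\Pic(D)$ is injective. So $D$ has positive degree on every other curve of $S_9$. Hence $D$ is the only effective $\bQ$-divisor numerically equivalent to $-K_{S_9}$. Suppose that $G\equiv-K_S$ is effective. Its image on $S_9$ is $D$. Since the remaining points do not lie on $D$, we get $G=D-\sum_{i\geq10}E_i$, a contradiction.
\end{itemize}
Products with affine spaces give examples in every dimension at least three, since an lc boundary on a product restricts to an lc boundary on a general slice. There are no examples in dimension two by \cite{ev}.
\end{exam}

The last example shows how Theorem \ref{thm-main} depends on the polarization.

\begin{exam}
Let $S$ be the blow-up of $\bP^2$ at $n$ very general points. For $d\geq3$, the divisor $L=dH-\sum_iE_i$ is ample if $d^2>n$ (\cite{kuchle}, \cite{xu}). Take $d=4$. For $n\leq11$, the deformation class of $(S,L)$ degenerates to a normal toric surface by Corollary \ref{cor-plane}. For $12\leq n\leq15$, it does not degenerate to any polarized surface whose cone is of klt type. On the other hand, the same surfaces degenerate to $\bP(1,n-1,n)$ when they are polarized as in Theorem \ref{thm-quotient}.
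\end{exam}

\end{document}
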